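# GOE statistics for Erdős–Rényi graphs of constant mean degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d$ be a large constant. We prove that the local eigenvalue process of the Erdős–Rényi graph $\mathbb G(N,d/N)$ converges to the GOE bulk process at almost every fixed energy in the bulk. The admissible energies are given by an explicit Diophantine condition, and a dense set of energies must be excluded. We also prove a local law on all scales $\eta\gg1/N$ and optimal $\ell^p$ delocalization at these energies. Bulk universality was previously known only for $d\ge(\log N)^{2+\varepsilon}$.

## 1. Introduction

Let $A$ be the adjacency matrix of $\mathbb G(N,d/N)$. Put $H=A/\sqrt d$ and $G(z)=(H-z)^{-1}$, and let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $H$. For fixed $d$, the empirical spectral measure converges in probability to a deterministic measure [BL]. We write $m_d$ for the Stieltjes transform of this limit.

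It has been predicted since Mirlin and Fyodorov [MF] that the bulk eigenvalues have GOE statistics once $d$ exceeds a constant. The best previous results are as follows.

* **Eigenvalues.** Bulk universality was proved for $d\gg N^{2/3}$ by Erdős, Knowles, Yau and Yin [EKYY], and for $d\ge N^\varepsilon$ by Huang, Landon and Yau [HLY]. Henheik and Knowles [HK] reached $d\ge(\log N)^{2+\varepsilon}$, using the loop equations of Bourgade and Huang [BH].
* **Eigenvectors.** Alt, Ducatez and Knowles [ADK] proved bulk delocalization away from zero for $d\gg\sqrt{\log N}$. For large fixed $d$, Jung and Lee [JL] proved a weak form of delocalization for most eigenvectors. Arras and Bordenave [AB] proved that the limiting tree has some absolutely continuous spectrum.
* **Regular graphs.** Bulk universality at fixed degree was proved by OpenAI [O1] and by He, Huang and Wang [HHW]. It was extended to weak diagonal disorder in [O2].

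Unlike a regular graph, $\mathbb G(N,d/N)$ has unbounded degrees and contains order $N$ isolated copies of every finite tree. Each tree eigenvalue therefore has multiplicity of order $N$. These eigenvalues are dense in $\mathbb R$ [S], so there is no interval on which universality holds at every energy.

**Definition.** An energy $E$ is *non-resonant* if there is $c_E>0$ such that
$$\operatorname{dist}(E\sqrt d,\operatorname{spec}A_\Gamma)\ge c_E\,d^{-n}\tag{1.1}$$
for every $n$ and every connected graph $\Gamma$ with $n$ vertices and at most one cycle.

Up to isomorphism there are at most $n^24^n$ such graphs. For $d>4$, the resonant energies therefore have Lebesgue measure zero, and Hausdorff dimension at most $\log4/\log d$.

Let $\mathrm{Sine}_1$ denote the GOE bulk point process with intensity one.

**Theorem 1.** Let $\kappa\in(0,1)$ and let $p\ge2$ be an integer. There is $d_0(\kappa,p)$ such that the following hold, as $N\to\infty$, for every fixed $d\ge d_0$ and every non-resonant $E\in[-2+\kappa,2-\kappa]$.

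**(a) Local law.** The finite limit $m_*=\lim_{\eta\downarrow0}m_d(E+i\eta)$ exists, and $\rho:=\operatorname{Im}m_*/\pi>0$. If $\eta_N\to0$ and $N\eta_N\to\infty$, then $N^{-1}\operatorname{Tr}G(E+i\eta_N)\to m_*$ in probability.

**(b) Delocalization.** For every $\Lambda>0$, the supremum of $N^{1/2-1/(2p)}\|u\|_{2p}$ over unit eigenvectors $u$ with eigenvalue within $\Lambda/N$ of $E$ is tight.

**(c) Universality.** In distribution, for the vague topology,
$$\sum_{\alpha=1}^N\delta_{N\rho(\lambda_\alpha-E)}\ \Longrightarrow\ \mathrm{Sine}_1 .$$

To my knowledge all three statements are new for bounded $d$. We do not treat small $d$ or locate the mobility edge.

**Explicit energies.** Suppose that $|E|\le2$ and that $x=E\sqrt d$ is a non-integer rational with denominator $l\le\sqrt d/3$, for example $x=1/2$. Then $|\det(A_\Gamma-x)|\ge l^{-n}$. The eigenvalues $\theta_i$ of $A_\Gamma$ satisfy $\sum\theta_i^2\le2n$, so $\prod_i(1+|x|+|\theta_i|)\le(3\sqrt d)^n$. Hence (1.1) holds with $c_E=1$.

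### Method

The starting point is the key idea of Erdős, Schlein and Yau [ESY, Sections 2 and 5]. Remove a vertex. The minor has almost the same spectral density, and the removed row is independent of it. A small-ball estimate then bounds the imaginary part of the Schur complement from below. This bounds the resolvent and the eigenvectors from above.

At constant degree, this argument fails at a positive fraction of the vertices. We apply it to a *set* of vertices, and show that it is exponentially unlikely to fail at all of them. Failures therefore form small clusters, on which (1.1) controls the resolvent. This leads to (a) and (b) in Sections 3 and 4.

For (c) we use the same Schur complement to *add* vertices. Attaching a fixed forest at random vertices changes the law of the graph by $o(1)$ in total variation. By delocalization, the row of a planted vertex of high degree acts like a Gaussian vector. Pendant trees tune its coupling constant to any value. The local spectrum is therefore invariant under Gaussian finite-rank perturbations, and hence under GOE perturbations. The theorem of Landon, Sosoe and Yau [LSY] then identifies it.

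The final passage from measure-preserving changes to GOE noise and [LSY] is also used in [O1, O2]. In those papers and in [HHW], Gaussian vectors come from the entropy method of Backhausz and Szegedy. Planting replaces that method by the central limit theorem. The use of hyperbolic geometry in Lemma 6 goes back to [FHS]; see also [AB, O2]. Lemma 7 is in the spirit of [S].

## 2. Notation and resolvent estimates

Set $a=p+41$ and $r=10a+2$. Throughout, $d$ is large in terms of $\kappa$ and $p$ only, and $N$ is large. Constants $C,c$ may depend on $\kappa,p,d,E$, whereas $C_\kappa$ depends only on $\kappa$. Let $\mathbb H$ be the open upper half-plane. Write $\eta=\operatorname{Im}z$, $M=N\eta$, and
$$\mathcal Z=\{z:|\operatorname{Re}z-E|\le N^{-1/2},\ 1/N\le\eta\le2\},\qquad s(w)=\frac1N\operatorname{Tr}G\Big(E+\frac wN\Big).$$

**Proposition 2.**

1. For each fixed $w\in\mathbb H$, the variables $N^{-1}\sum_j|G_{jj}(E+w/N)|^p$ are tight.
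2. The limit $m_*$ exists and lies in $\mathbb H$. If $z_N\in\mathcal Z$, $\eta\to0$ and $M\to\infty$, then $N^{-1}\operatorname{Tr}G(z_N)\to m_*$ in probability.
3. There are $C_0,C$ such that, for every fixed $w\in\mathbb H$,
$$\limsup_{N\to\infty}\mathbb P\big(|s(w)|>C_0\text{ or }\operatorname{Im}s(w)<1/C_0\big)\le C(\operatorname{Im}w)^{-40}.$$

Part 2 gives Theorem 1(a). Part 1 gives Theorem 1(b), because the eigenvectors there satisfy $N|u_j|^2\le(1+\Lambda^2)\operatorname{Im}G_{jj}(E+i/N)$.

Let $m=m(z)$ be the Stieltjes transform of the semicircle law, so that $m+1/m=-z$ and $|m|\le1$. Choose $\sigma=\sigma(\kappa)\in(0,1)$ such that $\operatorname{Im}m\ge\sigma$ for $|\operatorname{Re}z|\le2-\kappa/2$ and $0\le\eta\le2$. Put $\epsilon=\sigma/8$ and
$$\nu_z=\frac1N\sum_j\delta_{G_{jj}(z)},\qquad L_z(\nu)=\int\min(|g-m|,1)\,d\nu(g),$$
$$\Omega(z)=\{L_z(\nu_z)\le\epsilon\},\qquad\Omega^*(z)=\bigcap_{\eta\le\eta'\le2}\Omega(\operatorname{Re}z+i\eta').$$

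The Ward identity $\eta\|Ge_j\|^2=\operatorname{Im}G_{jj}$ gives $|\eta\partial_\eta G_{jj}|\le|G_{jj}|$. The same bound holds for $m$. Consequently,
$$\eta|G_{jj}|\text{ is nondecreasing in }\eta,\qquad L_z(\nu_z)\text{ is 3-Lipschitz in }\log\eta.\tag{2.1}$$

For a vertex set $S$, let $G^{(S)}$ be the resolvent of the restriction of $H$ to $S^c$, padded with zeros. The matrix $G-G^{(S)}=G_{\cdot S}(G_{SS})^{-1}G_{S\cdot}$ has rank at most $|S|$ and norm at most $2/\eta$. Its trace norm therefore satisfies
$$\|G-G^{(S)}\|_1\le2|S|/\eta.\tag{2.2}$$
This plays the role of interlacing in [ESY].

## 3. The Erdős–Schlein–Yau bound for a set of vertices

For a vertex $o$, define
$$\mathcal L_o=\{y:|G_{yo}|^2>d\operatorname{Im}G_{oo}\}.$$

**Lemma 3.** Let $z\in\mathcal Z$, and let $S$ be a set of $n\ge1$ vertices with $d^n\le M$. Then
$$\mathbb P\Big(\Omega(z),\ S\subset\bigcup_{o\in S}\mathcal L_o\ \Big|\ A_{SS}\Big)\le Cd^{-rn}.$$

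*Proof.* We may assume that $M$ is large. Put
$$v_j=\sqrt\eta\,G^{(S)}e_j,\qquad V_x=\sum_{j\notin S}A_{xj}v_j\quad(x\in S).$$
For $o\in S$, the vector $\psi=Ge_o$ satisfies $\sqrt{\eta d}\,\psi_{S^c}=-\sum_{x\in S}\psi_xV_x$. Suppose that some $y\in S$ satisfies
$$\operatorname{dist}\big(V_y,\operatorname{span}\{V_x:x\in S\setminus\{y\}\}\big)\ge1.\tag{3.1}$$
Then $d\operatorname{Im}G_{oo}=d\eta\|\psi\|^2\ge|\psi_y|^2$, so $y\notin\mathcal L_o$ for every $o\in S$. It suffices to find such a $y$.

Let $J=\{j\notin S:|G^{(S)}_{jj}-m|\le\sigma/2\}$. For $j\in J$ we have $\sigma/2\le\|v_j\|^2\le2$. On $\Omega(z)$, (2.2) gives
$$\frac1N\sum_j\min(|G^{(S)}_{jj}-m|,1)\le\epsilon+\frac{2n}M\le\frac\sigma4,$$
and hence $|J|\ge N/2$. Condition on $A_{SS}$ and on a realization of $A_{S^cS^c}$ with $|J|\ge N/2$.

The numbers of neighbours in $J$ of the vertices of $S$ are independent binomial variables with means in $[d/2,d]$. Each lies outside $[d/4,2d]$ with probability at most $e^{-d/16}+e^{-d/3}\le d^{-r}$. Except with probability $d^{-rn}$, some $y\in S$ therefore has between $d/4$ and $2d$ neighbours in $J$. Condition on these numbers and take the first such $y$.

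Choose an integer $k=k(\sigma,r)>2r$ with
$$\sqrt{(k-2r)(\sigma/2-k^{-2})}\ge2+2\sqrt2\,r.$$
We may assume that $d/4\ge k$. List the neighbours of $y$ in $J$ in random order. Reveal all edges except those from $y$ to the last $k$ neighbours $j_1,\dots,j_k$.

Let $\mathcal V$ be the span of the revealed vectors $V_x$, $x\ne y$, and $V_y-\sum_lv_{j_l}$. Let $P_l$ be the orthogonal projection onto the span of $\mathcal V$ and $v_{j_1},\dots,v_{j_{l-1}}$. Given the past, $j_l$ is uniform on at least $N/3$ indices. Moreover,
$$\sum_j\|P_lv_j\|^2=\eta\|P_lG^{(S)}\|_{\rm HS}^2\le(n+k)/\eta .$$
So $\|P_lv_{j_l}\|>1/k$ has conditional probability at most $3k^2(n+k)/M\le CM^{-1/2}$. The probability that this occurs for at least $2r$ values of $l$ is at most $CM^{-r}\le Cd^{-rn}$.

Otherwise $\|\sum_lP_lv_{j_l}\|\le1+2\sqrt2\,r$. The vectors $(1-P_l)v_{j_l}$ are orthogonal to each other and to $\mathcal V$. At least $k-2r$ of them have squared norm at least $\sigma/2-k^{-2}$. Hence $\operatorname{dist}(\sum_lv_{j_l},\mathcal V)\ge1$, which implies (3.1). ∎

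Let $\mathcal U$ be the event that every connected subgraph with $n$ vertices, where $d^n\le N^{1/4}$, has at most one cycle. Counting spanning trees with two additional edges gives
$$\mathbb P(\mathcal U^c)\le\sum_{d^n\le N^{1/4}}\binom Nn n^{n+2}(d/N)^{n+1}=o(1).$$

**Lemma 4.** Let $z\in\mathcal Z$.

1. For $1\le t\le M$, we have $\mathbb P(\mathcal U\cap\Omega(z),\,|G_{oo}|>t)\le Ct^{-2a}$.
2. For all $t\ge1$, we have $\mathbb P(\mathcal U\cap\Omega^*(z),\,|G_{oo}|>t)\le Ct^{-a}$.
3. There is $C_2$ such that, if $z=E+w/N$ with $w$ fixed and $M=\operatorname{Im}w\ge d$, then
$$\limsup_{N\to\infty}\mathbb P\Big(\Omega^*(z),\ \int|g|\,d\nu_z>C_2\Big)\le CM^{-40}.$$

*Proof.* Let $\mathcal C$ be the component of $o$ in the graph induced on $\mathcal L_o$, with $\mathcal C=\emptyset$ if $o\notin\mathcal L_o$. Put $\ell_o=|\mathcal C|$. The expected number of $n$-vertex subtrees containing $o$ is
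$$\binom{N-1}{n-1}n^{n-2}(d/N)^{n-1}\le(ed)^n\le d^{2n}.$$
Lemma 3 and a union bound give
$$\mathbb P(\Omega(z),\ell_o\ge n)\le Cd^{-(r-2)n}\qquad(d^n\le M).\tag{3.2}$$
Let $\mathcal B_{o,n}$ be the event that some vertex within distance $n$ of $o$ has degree greater than $d^n$. Counting paths from $o$ gives
$$\mathbb P(\mathcal B_{o,n})\le(n+1)d^ne^{2d+1-d^n}\le Cd^{-rn}.\tag{3.3}$$

We claim that there is $C_1\ge1$ such that, for $d^n\le N^{1/4}$,
$$|G_{oo}|\le C_1d^{5n}\quad\text{on }\ \mathcal U\cap\{\ell_o<n\}\cap\mathcal B_{o,n}^c.\tag{3.4}$$
If $\ell_o=0$, then $|G_{oo}|\le d$. Otherwise $\psi=Ge_o$ satisfies
$$(H_{\mathcal{CC}}-z)\psi_{\mathcal C}=e_o-H_{\mathcal C\mathcal C^c}\psi_{\mathcal C^c}.$$
By (1.1), $\|(H_{\mathcal{CC}}-z)^{-1}\|\le Cd^n$. At most $nd^n$ edges leave $\mathcal C$, and their outer endpoints are not in $\mathcal L_o$. Thus
$$|G_{oo}|\le Cd^n\big(1+nd^n|G_{oo}|^{1/2}\big),$$
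which proves (3.4).

*Part 1.* We may assume that $t\ge C_1d^5$. Apply (3.2)–(3.4) with the largest $n$ such that $C_1d^{5n}\le t$, and recall that $r-2=10a$.

*Part 2.* Only $M<t<1/\eta$ needs proof. Put $M'=\sqrt{tM}\le\sqrt N$. By (2.1), $|G_{oo}(z)|>t$ implies $|G_{oo}(\operatorname{Re}z+iM'/N)|>M'$. Part 1 bounds the probability by $C(M')^{-2a}\le Ct^{-a}$.

*Part 3.* For $n\ge1$ with $d^n\le M$, let $\chi_n$ be the fraction of vertices with $\ell_o\ge n$. Set $q=\lfloor n^{-1}\log_dM\rfloor$, so that $\sqrt M\le d^{nq}\le M$.

With probability $1-o(1)$, the vertices $1,\dots,q$ are at mutual distances greater than $2n$. In that case $\ell_1,\dots,\ell_q\ge n$ requires $q$ disjoint $n$-vertex trees, the $i$th containing $i$ and contained in $\mathcal L_i$. Lemma 3, applied to their union, gives
$$\mathbb E[1_{\Omega(z)}\chi_n^q]\le Cd^{-(r-2)nq}+o(1).$$
Hence $\mathbb P(\Omega(z),\chi_n>d^{-6n})\le CM^{-(r-8)/2}+o(1)$.

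The graph converges locally in probability to the Poisson Galton–Watson tree [vdH, Chapter 2]. So the fraction of vertices satisfying $\mathcal B_{o,n}$ converges in probability to a constant, which obeys the bound (3.3).

Now use (3.4) and a union bound over $n$. On $\Omega(z)$, except with probability $CM^{-40}+o(1)$, we have $\nu_z(|g|>C_1d^{5n})\le Cd^{-6n}$ for all these $n$. This implies $\int\min(|g|,M)\,d\nu_z\le C$. Finally, part 2 gives
$$\mathbb E\Big[1_{\mathcal U\cap\Omega^*(z)}\int(|g|-M)_+\,d\nu_z\Big]\le CM^{1-a},$$
and Markov's inequality finishes the proof. ∎

## 4. The cavity equation

Let $\overline{\mathbb H}=\mathbb H\cup\mathbb R$. Equip the compact space $\overline{\mathbb H}\cup\{\infty\}$ with the chordal metric $|g-h|/\sqrt{(1+|g|^2)(1+|h|^2)}$. This metric is at most $\min(|g-h|,1)$ and is invariant under $g\mapsto-1/g$. Let $\mathsf W_1$ be the associated Wasserstein distance.

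For a probability measure $\nu$ on $\overline{\mathbb H}$, let $\mathcal T_z\nu$ be the law of
$$-\frac1{z+\Sigma},\qquad\Sigma=\frac1d\sum_jg_j,$$
where $(g_j)$ is a Poisson process with intensity measure $d\cdot\nu$.

**Lemma 5.** For every $\delta>0$ and $z\in\mathcal Z$,
$$\mathbb P\Big(\mathsf W_1(\nu_z,\mathcal T_z\nu_z)>\delta+d\cdot\nu_z(|g|>\sqrt M)\Big)\le C_\delta e^{-c_\delta\sqrt M}.$$

*Proof.* We may assume that $M$ is large. Let $f$ be 1-Lipschitz with values in $[0,1]$, and let $q=\lfloor\sqrt M\rfloor$. Choose distinct vertices $o_1,\dots,o_q$ uniformly and independently of $A$. Set
$$S_i=\{o_1,\dots,o_i\},\qquad f_i=f\big(G^{(S_{i-1})}_{o_io_i}\big).$$
We estimate $q^{-1}\sum_if_i$ using two different filtrations.

First reveal $A$, and then $o_1,o_2,\dots$ in turn. By (2.2),
$$\mathbb E[f_i\mid A,o_1,\dots,o_{i-1}]=\int f\,d\nu_z+O(q/M).\tag{4.1}$$

Second, let $\mathcal F_i$ be generated by $o_1,\dots,o_q$ and the graph on $S_i^c$. Then $\mathcal F_i\subset\mathcal F_{i-1}$, and $f_i$ is $\mathcal F_{i-1}$-measurable. The Schur complement formula gives
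$$\mathbb E[f_i\mid\mathcal F_i]=\mathbb E_\xi\, f\Big(-\frac1{z+\xi^TG^{(S_i)}\xi/d}\Big),$$
where $\xi$ has fresh independent Bernoulli$(d/N)$ entries. For the realized graph, we make three replacements on the right.

* Replace $G^{(S_i)}$ by $G$. Since $\|\mathbb E\xi\xi^T\|\le(d+d^2)/N$, (2.2) bounds the error by $Cq/M$.
* Delete the off-diagonal entries of $G$. The probability that $\xi$ selects an index with $|G_{jj}|>\sqrt M$ is at most $d\cdot\nu_z(|g|>\sqrt M)$. For every other $j$, the Ward identity gives $N^{-1}\sum_k|G_{jk}|\le M^{-1/4}$. So the remaining error is at most $CM^{-1/4}$.
* Replace the Bernoulli variables by Poisson variables. This costs at most $d^2/N$.

Therefore
$$\Big|\mathbb E[f_i\mid\mathcal F_i]-\int f\,d(\mathcal T_z\nu_z)\Big|\le CM^{-1/4}+d\cdot\nu_z(|g|>\sqrt M).\tag{4.2}$$
Apply Azuma's inequality in both filtrations. Except with probability $4e^{-c\delta^2q}$, the averages over $i$ of the conditional expectations in (4.1) and (4.2) differ by at most $\delta/4$. A union bound over a finite $\delta/4$-net of the functions $f$ finishes the proof. ∎

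**Lemma 6.** Let $|\operatorname{Re}z|\le2-\kappa/2$ and $0\le\eta\le2$. Consider probability measures $\nu$ on $\overline{\mathbb H}$.

1. Suppose that $\mathsf W_1(\nu,\mathcal T_z\nu)\le e^{-d}$, and that either $L_z(\nu)\le\epsilon$ or $\eta=2$. Then $L_z(\nu)\le C_\kappa d^{-1/2}\le\epsilon/2$.
2. For real $z$, there is at most one $\nu$ with $\mathcal T_z\nu=\nu$ and $L_z(\nu)\le\epsilon$.

*Proof.* Put $K=8/\sigma$ and $\beta=e^{-d/16}$.

*Part 1.* If $L_z(\nu)\le\epsilon$, then $\nu(|g-m|\le\sigma/2)\ge3/4$. With probability at least $1-\beta$, at least $d/4$ of the $g_j$ then have imaginary part at least $\sigma/2$. So under either hypothesis,
$$\mathbb P\big(\operatorname{Im}(z+\Sigma)<1/K\big)\le\beta.\tag{4.3}$$
It follows that $\nu(|g|>2K)\le\beta+C_\kappa e^{-d}\le2\beta$.

Let $\phi$ equal $1$ on $[0,2K]$, vanish on $[3K,\infty)$, and be linear in between. Put $\mu=\int g\phi(|g|)\,d\nu$. Under either hypothesis $\operatorname{Im}(z+\mu)\ge1/K$, so $\mu'=-1/(z+\mu)$ satisfies $|\mu'|\le K$. Truncating the summands of $\Sigma$ and computing the variance gives
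$$\mathbb E\min(|\Sigma-\mu|,1)\le2d\beta+3Kd^{-1/2}.$$
Hence $\mathsf W_1(\nu,\delta_{\mu'})\le C_\kappa d^{-1/2}$. Testing against $g\phi(|g|)$ gives $|\mu-\mu'|\le C_\kappa d^{-1/2}$. Therefore
$$|\mu-m|\,|\mu-1/m|=|\mu^2+z\mu+1|\le C_\kappa d^{-1/2}.$$
Since $\operatorname{Im}(\mu-1/m)\ge\sigma$, we obtain $|\mu'-m|\le C_\kappa d^{-1/2}$. Part 1 follows.

*Part 2.* Let $\nu,\nu'$ be two such fixed points. Given a coupling $\gamma$ of them, take a Poisson process $(g_j,h_j)$ with intensity $d\cdot\gamma$, and set
$$\Sigma=\frac1d\sum g_j,\quad\Sigma'=\frac1d\sum h_j,\quad g=-\frac1{z+\Sigma},\quad h=-\frac1{z+\Sigma'}.$$
The map $\gamma\mapsto\operatorname{Law}(g,h)$ is a continuous self-map of the compact convex set of couplings. By the Schauder–Tychonoff theorem, we may assume that $(g,h)$ has law $\gamma$.

Let $\varrho(g,h)=|g-h|/|g-\bar h|\in[0,1]$, with $\varrho(g,g)=0$. It is invariant under real translations, positive dilations and $g\mapsto-1/g$. For $t<1$, the condition $\varrho\le t$ is equivalent to
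$$|g-h|\le\frac{2t}{\sqrt{1-t^2}}\sqrt{\operatorname{Im}g\operatorname{Im}h}.$$
By Cauchy–Schwarz, this condition is preserved under sums of pairs. Writing $\varrho_j=\varrho(g_j,h_j)$, we get
$$\varrho(g,h)^2=\varrho(\Sigma,\Sigma')^2\le\sum_j\varrho_j^2 .$$

Put $\Delta^2=\mathbb E\varrho(g,h)^2$. Call a pair *regular* if both entries have modulus at most $K$. A regular pair satisfies $|g-h|\le2K\varrho(g,h)$.

Let $\mathcal E=\{\min(\operatorname{Im}\Sigma,\operatorname{Im}\Sigma')<1/K\}$. By (4.3), $\mathbb P(\mathcal E)\le2\beta$. The event $\mathcal E$ persists when a point of the Poisson process is deleted. The Mecke formula therefore gives
$$\mathbb E\Big[1_{\mathcal E}\sum_j\varrho_j^2\Big]\le2d\beta\Delta^2.$$
Off $\mathcal E$ the pair $(g,h)$ is regular. Thus the irregular pairs have $\gamma$-measure at most $2\beta$, and the integral of $\varrho^2$ over them is at most $2d\beta\Delta^2$.

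Let $\mathcal F$ be the union of $\mathcal E$ and the event that some $(g_j,h_j)$ is irregular. A second use of the Mecke formula gives
$$\mathbb P(\mathcal F)\le4d\beta,\qquad\mathbb E[1_{\mathcal F}\,\varrho(g,h)^2]\le6d^2\beta\Delta^2.\tag{4.4}$$

Let $U=d^{-1}\sum_{j\text{ regular}}(g_j-h_j)$ and $u=\mathbb EU$. Off $\mathcal F$ we have $g-h=ghU$ and $\varrho(g,h)\le K|U|$. Hence
$$\Delta^2\le K^2\,\mathbb E|U|^2+6d^2\beta\Delta^2,\qquad\mathbb E|U|^2\le|u|^2+4K^2\Delta^2/d.$$
For large $d$, these imply $\mathbb E|U|^2\le2|u|^2$ and $\Delta\le2K|u|$.

Since $(g,h)$ has law $\gamma$, we also have $u=\mathbb E[(g-h)1_{\rm regular}]$. Thus
$$(1-m^2)u=\mathbb E\big[(gh1_{\mathcal F^c}-m^2)U\big]+\mathbb E\big[(g-h)1_{\rm regular}1_{\mathcal F}\big].$$
Part 1 and (4.4) give $\|gh1_{\mathcal F^c}-m^2\|_{L^2}\le C_\kappa d^{-1/4}$. The last term has modulus at most $2K\sqrt{6d^2\beta}\,\Delta$. Since $|1-m^2|=2\operatorname{Im}m\ge2\sigma$, we obtain $2\sigma|u|\le C_\kappa d^{-1/4}|u|$. So $u=0$, $\Delta=0$ and $\nu=\nu'$. ∎

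### Proof of Proposition 2

Lemma 5, Lemma 4(1) and Markov's inequality give
$$\mathbb P\big(\mathcal U\cap\Omega(z),\ \mathsf W_1(\nu_z,\mathcal T_z\nu_z)>\delta\big)\le C_\delta M^{-a}.\tag{4.5}$$
At $\eta=2$ this holds without the restriction to $\Omega(z)$, because $|G_{jj}|\le1/2$.

Fix $\operatorname{Re}z$ and descend along the heights $\eta_j=2e^{-j\epsilon/6}$, using $\delta=e^{-d}$. Outside the event in (4.5), Lemma 6(1) gives $L\le\epsilon/2$ at height $\eta_j$. Then (2.1) gives $L\le\epsilon$ on $[\eta_{j+1},\eta_j]$, so the induction continues. Summing the geometric series of failure probabilities yields
$$\mathbb P(\mathcal U\setminus\Omega^*(z))\le CM^{-a}.\tag{4.6}$$
Also, Lemma 4(2) gives
$$\mathbb E\Big[1_{\mathcal U\cap\Omega^*(z)}\int|g|^p\,d\nu_z\Big]\le C.\tag{4.7}$$

For part 1, apply (4.6) and (4.7) at $E+(\operatorname{Re}w+iM)/N$, with $M$ an arbitrarily large constant. Then use the monotonicity in (2.1).

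Part 3 follows from (4.6) and Lemma 4(3), since $\operatorname{Im}\int g\,d\nu_z\ge3\sigma/8$ on $\Omega(z)$.

For part 2, (4.5)–(4.7) show that, with probability at least $1-C/B-o(1)$,
$$\int|g|^2d\nu_{z_N}\le B,\qquad L_{z_N}(\nu_{z_N})\le\epsilon,\qquad\mathsf W_1(\nu_{z_N},\mathcal T_{z_N}\nu_{z_N})=o(1).$$
The measures with second moment at most $B$ form a compact set, on which $(z,\nu)\mapsto\mathcal T_z\nu$ and $\nu\mapsto\int g\,d\nu$ are continuous. So every limit point of a sequence with these three properties is a fixed point of $\mathcal T_E$ with $L_E\le\epsilon$.

By Lemma 6(2), there is exactly one such fixed point $\nu_*$. Hence $N^{-1}\operatorname{Tr}G(z_N)\to m_*:=\int g\,d\nu_*\in\mathbb H$ in probability. The argument applies along any subsequence of $N$.

Finally, let $\eta_k\downarrow0$. Choose $N_k$ growing so fast that $N_k\eta_k\to\infty$ and $N_k^{-1}\operatorname{Tr}G(E+i\eta_k)-m_d(E+i\eta_k)\to0$ in probability. This shows that $m_d(E+i\eta_k)\to m_*$. ∎

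## 5. Planting Gaussian perturbations

A *gadget* is a finite forest $\Gamma$ whose vertices are divided into terminals $\mathsf T$ and internal vertices $\mathsf I$, with no edge between two terminals. With $H^\Gamma=A_\Gamma/\sqrt d$, define
$$Q_\Gamma(z)=-H^\Gamma_{\mathsf{TI}}(H^\Gamma_{\mathsf{II}}-z)^{-1}H^\Gamma_{\mathsf{IT}}.$$
By (1.1), $E\ne0$ and $Q_\Gamma$ is analytic near $E$. Disjoint unions of gadgets give direct sums of these matrices.

**Lemma 7.** For every real $\theta\ne0$ and every $\varsigma\in\{\pm1\}^D$, the matrix $\theta\varsigma\varsigma^T$ is a limit of matrices $Q_\Gamma(E)$ with $D$ terminals.

*Proof.* By scaling, we may work with $A_\Gamma$ at the energy $x=E\sqrt d$. The Schur complement can be computed one vertex at a time. Eliminating a vertex with diagonal entry $v$ and vector of edge weights $b$ adds $bb^T/(x-v)$ to the remaining matrix.

A pendant leaf thus adds $1/x$ to the diagonal entry of its neighbour. A star with $L$ leaves, attached by its centre, adds $x/(x^2-L)$. For large $L$ this number has the opposite sign to $1/x$, and it tends to zero. Finite sums of these numbers are therefore dense in $\mathbb R$. So pendant trees can approximate any prescribed diagonal entries.

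Take an internal vertex $h$. Join it directly to each terminal with $\varsigma_j=1$. Join it to each of the $D_-$ other terminals by a path of length two. Prescribe the diagonal entry $x+1$ at each middle vertex, $1$ at each terminal with $\varsigma_j=-1$, and $x-1/\theta+D_-$ at $h$.

Eliminating the middle vertex next to terminal $j$ adds $-(e_h+e_j)(e_h+e_j)^T$. After these eliminations the terminals have zero diagonal entries, while $h$ has diagonal entry $x-1/\theta$ and edge weights $\varsigma$. Eliminating $h$ gives $\theta\varsigma\varsigma^T$. The result is continuous in the prescribed diagonal entries. ∎

**Lemma 8.** Fix a gadget with $\ell$ internal vertices. Attach it to $\mathbb G(N,d/N)$ by identifying its terminals with uniformly chosen distinct vertices, and relabel all vertices uniformly. The resulting law has total variation distance $o(1)$ from $\mathbb G(N+\ell,d/N)$.

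*Proof.* Work in $\mathbb G(N+\ell,d/N)$. For an injection $\varphi$ of the vertices of $\Gamma$, let $\mathcal A_\varphi$ be the event that the edges incident to $\varphi(\mathsf I)$ are exactly the images of the edges of $\Gamma$. The planted law is the uniform mixture of the laws conditioned on the events $\mathcal A_\varphi$. Its density is therefore $U/\mathbb EU$, where $U=\sum_\varphi1_{\mathcal A_\varphi}$.

Suppose that $\Gamma$ has $n$ vertices and $k$ edges. Then $\mathbb P(\mathcal A_\varphi)\sim(d/N)^ke^{-d\ell}$. Two injections with disjoint images have joint probability asymptotic to the square of this quantity.

If the images share $v\ge1$ vertices, they share at most $v-1$ edges, because $\Gamma$ is a forest. Such pairs contribute
$$O(N^{2n-v}N^{-2k+v-1})=O\big((\mathbb EU)^2/N\big)$$
to $\mathbb EU^2$. Hence $U/\mathbb EU\to1$ in $L^2$. ∎

We now pass to microscopic units. Put $X_N=N(H-E)$ and $R(w)=(X_N-w)^{-1}$, so that $s(w)=\operatorname{Tr}R(w)$.

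A *test function* is a function on real symmetric matrices of any size, of the form
$$\Phi(X)=F\big(\operatorname{Tr}(X-w_1)^{-1},\dots,\operatorname{Tr}(X-w_J)^{-1}\big),\qquad F\in C_c^\infty(\mathbb C^J),\ w_j\in\mathbb H.$$
Constants may now depend on $\Phi$. We repeatedly use the identity
$$\|(X-w)^{-1}\|_{\rm HS}^2=\operatorname{Im}\operatorname{Tr}(X-w)^{-1}/\operatorname{Im}w.\tag{5.1}$$
If $P=1_{[-\Lambda,\Lambda]}(X_N)$ and $P'=1-P$, the spectral theorem gives
$$\begin{gathered}\operatorname{rank}P\le2\Lambda\operatorname{Im}s(i\Lambda),\qquad\|P'X_N^{-1}\|_{\rm HS}^2\le2\operatorname{Im}s(i\Lambda)/\Lambda,\\ NP_{jj}\le(1+\Lambda^2)\operatorname{Im}G_{jj}(E+i/N).\end{gathered}\tag{5.2}$$
Here $P'X_N^{-1}$ is defined to be zero on the range of $P$.

**Proposition 9.** Fix nonzero real numbers $\tau_1,\dots,\tau_k$. Let $Z_1,\dots,Z_k$ be standard Gaussian vectors in $\mathbb R^N$, independent of each other and of $H$. For every test function,
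$$\mathbb E\Phi\Big(X_N+\sum_l\tau_lZ_lZ_l^T\Big)-\mathbb E\Phi(X_N)\to0.$$

*Proof.* Let $\boldsymbol\tau=\operatorname{diag}(\tau_l)$ and $Z=(Z_1,\dots,Z_k)$. For a real $N\times k$ matrix $Y$, put
$$f_Y(w)=\det\big(1+\boldsymbol\tau Y^TR(w)Y\big).$$
The resolvent of $X_N+Y\boldsymbol\tau Y^T$ has trace $s-f_Y'/f_Y$. We introduce parameters $\delta$ and $D$, and take limits in the order $N\to\infty$, $\delta\to0$, $D\to\infty$.

*Step 1: planting.* For $l\le k$ and $j\le D$, choose independent uniform vertices $i_{lj}$ and independent uniform signs $\varsigma_{lj}$. The vertices are distinct with probability $1-o(1)$. Let $Y$ have columns
$$Y_l=\sqrt{N/D}\,\sum_{j=1}^D\varsigma_{lj}e_{i_{lj}}.$$
For each of the finitely many sign patterns, Lemma 7 provides a gadget with
$$\|Q_\Gamma(E)-Q\|\le\delta,\qquad Q=\bigoplus_l\frac{\tau_l}D\,\varsigma_l\varsigma_l^T.$$
Attach it at the vertices $i_{lj}$, and let $H'$ be the new adjacency matrix divided by $\sqrt d$. Apply Lemma 8 both to this gadget and to the gadget with the same vertices and no edges. The added isolated vertices change $s$ by $O(1/N)$, since $E\ne0$. Hence
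$$\mathbb E\Phi(N(H'-E))-\mathbb E\Phi(X_N)\to0.\tag{5.3}$$

For $z=E+w/N$, the Schur complement formula gives
$$\det(H'-z)=\det(H^\Gamma_{\mathsf{II}}-z)\det(H-z)f_\Gamma(w),\qquad f_\Gamma(w)=\det\big(1+Q_\Gamma(z)G_{\mathsf{TT}}(z)\big).$$
So the resolvent of $N(H'-E)$ has trace $s-f_\Gamma'/f_\Gamma+O_\Gamma(1/N)$. Also, $f_Y=\det(1+QG_{\mathsf{TT}})$.

For fixed $w$, the entries of $G_{\mathsf{TT}}$ and their $w$-derivatives are tight. For the diagonal entries this is Proposition 2(1). The off-diagonal entries have conditional second moment $\|R(w)\|_{\rm HS}^2$, which is tight by (5.1). For the derivatives, the Ward identity gives
$$|\partial_wG_{ij}|\le(\operatorname{Im}G_{ii}\operatorname{Im}G_{jj})^{1/2}/\operatorname{Im}w.$$
It follows that, for fixed $D$ and $w$,
$$(f_\Gamma,f_\Gamma')(w)-(f_Y,f_Y')(w)\to0\quad\text{in probability}.\tag{5.4}$$

*Step 2: the central limit theorem.* Let $B$ range over the matrices $R(w_j)$ and $R(w_j)^2$. We claim that the Lévy–Prokhorov distance between the conditional laws, given $H$, of $(Y^TBY)_B$ and $(Z^TBZ)_B$ tends to zero in probability.

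Split $B=PB+P'B$, with $P$ as in (5.2). Direct computation gives
$$\mathbb E\Big[|Y_l^TP'BY_{l'}-\delta_{ll'}\operatorname{Tr}P'B|^2\ \Big|\ H\Big]\le2\|P'B\|_{\rm HS}^2+\frac1{DN}\sum_i|N(P'B)_{ii}|^2.$$
The same bound holds for $Z$ without the last term.

For large $\Lambda$, the first term is at most $C\operatorname{Im}s(i\Lambda)/\Lambda$. By Proposition 2(3), this is small in probability. For fixed $\Lambda$, the last term is $D^{-1}$ times a tight variable. This follows from Proposition 2(1), (5.2), and the bounds
$$|(PB)_{ii}|\le\|B\|P_{ii},\qquad|(R(w)^2)_{ii}|\le\operatorname{Im}R_{ii}(w)/\operatorname{Im}w.$$

It remains to compare $PY_l$ with $PZ_l$. Given $H$, the vectors $PY_l$ are independent. Each is a normalized sum of $D$ independent centred vectors with covariance $P$ and fourth moment $N^{-1}\sum_i(NP_{ii})^2$. This moment and the rank of $P$ are tight, by (5.2) and Proposition 2(1). Lyapunov's central limit theorem therefore applies as $D\to\infty$. Since $\Lambda$ can be arbitrarily large, the claim follows.

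*Step 3: the denominators.* We show that $1/f_Z(w_j)$ is tight. For $y>0$, (5.2) gives
$$\operatorname{Im}s(iy)\le\operatorname{rank}P/y+2y\operatorname{Im}s(i\Lambda)/\Lambda.$$
Take $y$ large and then $\Lambda$ large. By Proposition 2(3), $\operatorname{rank}P\ge k$ with asymptotic probability arbitrarily close to one.

On this event, $Z^T\operatorname{Im}R(w_j)Z$ dominates $c_\Lambda$ times a $k\times k$ Wishart matrix with $k$ degrees of freedom. That matrix is almost surely positive definite, and its law does not depend on $N$. Tightness now follows from
$$|f_Z(w_j)|\ge|\det\boldsymbol\tau|\;\lambda_{\min}\big(Z^T\operatorname{Im}R(w_j)Z\big)^k.$$

Thus the vector with components $(s,f_Z,f_Z')(w_j)$ is tight in $(\mathbb C\times(\mathbb C\setminus\{0\})\times\mathbb C)^J$. By (5.4) and Step 2, its law is asymptotically the same as that of the vector with components $(s,f_\Gamma,f_\Gamma')(w_j)$. The function $F((s-f'/f)(w_j)_{j\le J})$ is bounded and continuous on this space. Together with (5.3), this proves the proposition. ∎

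## 6. From finite rank to the GOE

Let $W$ be an independent GOE matrix, normalized by $\mathbb EW_{ij}W_{kl}=\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. The estimates in this section do not depend on the dimension. The reason is that $F$ has compact support, so (5.1) bounds the Hilbert–Schmidt norms of the resolvents wherever they matter.

**Proposition 10.** For every fixed $T>0$ and every test function,
$$\mathbb E\Phi(X_N+\sqrt T\,W)-\mathbb E\Phi(X_N)\to0.$$

*Proof.* Let $Z$ be an $N\times2$ standard Gaussian matrix, $\mathsf J=\operatorname{diag}(1,-1)/\sqrt2$, and $V=Z\mathsf JZ^T$. Then $V$ is centred and has the same covariance as $W$. We claim that, for $0<\tau\le1$ and uniformly in deterministic $X$ of any size,
$$\Big|\mathbb E\Phi(X+\tau V)-\Phi(X)-\frac{\tau^2}2\,\mathbb E\,\nabla^2\Phi(X)[W,W]\Big|\le C\tau^3.\tag{6.1}$$

Put $R_j=(X-w_j)^{-1}$ and $\phi(t)=\Phi(X+tV)$. A rank-two perturbation changes $\operatorname{Tr}R_j$ by at most $4/\operatorname{Im}w_j$. So $\phi$ vanishes identically unless all $|\operatorname{Tr}R_j|$ are at most $C$. In that case $\|R_j\|_{\rm HS}\le C$, and
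$$\Xi=1+\sum_j\big(\|Z^TR_jZ\|+\|Z^TR_j^2Z\|\big)$$
satisfies $\mathbb E\Xi^3\le C$. The identity
$$\operatorname{Tr}(X+tV-w_j)^{-1}=\operatorname{Tr}R_j-t\operatorname{Tr}\big[(1+t\mathsf JZ^TR_jZ)^{-1}\mathsf JZ^TR_j^2Z\big]$$
shows that $|\phi^{(i)}(t)|\le C\Xi^i$ for $i\le3$ and $|t|\Xi\le1/2$.

The second-order Taylor remainder of $\phi$ at $\tau$ is therefore at most $C(\tau\Xi)^3$ when $\tau\Xi\le1/2$. The same bound holds when $\tau\Xi>1/2$, because $\phi$ is bounded. Taking expectations proves (6.1).

Now let $V_1,V_2,\dots$ be independent copies of $V$. For $0\le\theta\le T$, let $\mathcal N_\theta$ be an independent Poisson variable with mean $(T-\theta)/\tau^2$. By (6.1),
$$\Big|\frac{d}{d\theta}\,\mathbb E\Phi\Big(X_N+\sqrt\theta\,W+\tau\sum_{l\le\mathcal N_\theta}V_l\Big)\Big|\le C\tau.$$
At $\theta=0$, the expectation equals $\mathbb E\Phi(X_N)+o(1)$. This follows by conditioning on $\mathcal N_0$ and applying Proposition 9. Integrate over $\theta$, let $N\to\infty$, and then let $\tau\to0$. ∎

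The next lemma shows that the distant eigenvalues only produce a shift.

**Lemma 11.** Let $X$ be deterministic and real symmetric. Put
$$P=1_{[-\Lambda,\Lambda]}(X),\quad P'=1-P,\quad B=P'X^{-1},\quad b=\operatorname{Tr}B.$$
For $T\ge1$, and with $C$ depending only on $\Phi$,
$$\big|\mathbb E\Phi(X+\sqrt T\,W)-\mathbb E\Phi(X+\sqrt T\,PWP-TbP)\big|\le CT^2\|B\|_{\rm HS}.$$

*Proof.* The matrix $W'=W-PWP$ is independent of $PWP$. For every deterministic complex symmetric matrix $R$,
$$\mathbb E[W'RW']=(\operatorname{Tr}R)P'+(\operatorname{Tr}P'R)P+R-PRP.\tag{6.2}$$
Interpolate by
$$X^\theta=X+\sqrt T\,PWP+\sqrt\theta\,W'-(T-\theta)bP,\qquad0\le\theta\le T.$$
Append the conjugate points to the list of the $w_j$, and let $F_j,F_{jk}$ be the corresponding Wirtinger derivatives of $F$. Write
$$R_j=(X^\theta-w_j)^{-1},\qquad\zeta_j=\operatorname{Tr}P'R_j-b.$$
Gaussian integration by parts and (6.2) give
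$$\begin{aligned}\frac d{d\theta}\mathbb E\Phi(X^\theta)={}&\sum_j\mathbb EF_j\Big[\zeta_j\operatorname{Tr}PR_j^2+\operatorname{Tr}R_j\operatorname{Tr}P'R_j^2+\operatorname{Tr}R_j^2(R_j-PR_jP)\Big]\\&+\sum_{j,k}\mathbb EF_{jk}\operatorname{Tr}R_j^2(R_k^2-PR_k^2P).\end{aligned}\tag{6.3}$$
Use $Y-PYP=P'Y+PYP'$ and Cauchy–Schwarz. On the support of $F$, every term except the one containing $\zeta_j$ is then bounded by
$$C\sum_j\|P'R_j\|_{\rm HS}^2=C\sum_j\frac{\operatorname{Im}\zeta_j}{\operatorname{Im}w_j}.\tag{6.4}$$

Let $\Psi$ be a smooth function of $X^\theta$ with $|\Psi|+\|\nabla\Psi\|_{\rm HS}\le C$, supported where all $|\operatorname{Tr}R_j|\le C$. We claim that
$$|\mathbb E\Psi\zeta_j|\le CT\|B\|_{\rm HS}.\tag{6.5}$$
Taking the trace of $B(X^\theta-w_j)R_j=B$ gives
$$\zeta_j=w_j\operatorname{Tr}BR_j-\sqrt\theta\operatorname{Tr}BW'R_j.$$
On the support of $\Psi$, both $|\operatorname{Tr}BR_j|$ and $|\operatorname{Tr}BR_j^2|$ are at most $C\|B\|_{\rm HS}$. Let $W''$ be an independent copy of $W'$. Another integration by parts, using (6.2) and $BP=0$, gives
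$$\mathbb E[\Psi\operatorname{Tr}BW'R_j]=\sqrt\theta\,\mathbb E\Big[\nabla\Psi[W'']\operatorname{Tr}BW''R_j-\Psi\big(\operatorname{Tr}R_j\operatorname{Tr}BR_j+\operatorname{Tr}BR_j^2\big)\Big].$$
By Cauchy–Schwarz in $W''$, this has modulus at most $C\sqrt\theta\,\|B\|_{\rm HS}$. This proves (6.5).

For the first term of (6.3), apply (6.5) with $\Psi=F_j\operatorname{Tr}PR_j^2$. For the other terms, use (6.4), and apply (6.5) with a nonnegative compactly supported smooth function of the traces that equals one on the support of $F$. The derivative (6.3) is thus $O(T\|B\|_{\rm HS})$. Integrating over $\theta$ proves the lemma. ∎

## 7. Proof of Theorem 1(c)

We use the following result [LSY, Definition 2.1 and Theorem 2.2], stated at energy zero.

**Theorem (Landon–Sosoe–Yau).** Fix $\delta,c,C>0$. Let $V$ be deterministic real diagonal $n\times n$ matrices with $\|V\|\le n^C$, and put $m_V(\zeta)=n^{-1}\operatorname{Tr}(V-\zeta)^{-1}$. Suppose that
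$$n^{\delta-1}\le y_*\le n^{-\delta},\qquad x_*\le n^{-\delta},\qquad n^\delta y_*\le t\le n^{-\delta}x_*^2,$$
and that
$$c\le\operatorname{Im}m_V(x+iy)\le C\qquad\text{for }|x|\le x_*,\ y_*\le y\le10.$$
Let $m_{\rm fc}(\zeta)$ be the unique solution in $\mathbb H$ of $m_{\rm fc}=m_V(\zeta+tm_{\rm fc})$, and put $\rho_{\rm fc}=\pi^{-1}\operatorname{Im}m_{\rm fc}(i0)$. Let $\mu_i$ be the eigenvalues of $V+\sqrt{t/n}\,W$. Then all correlation functions of $\sum_i\delta_{n\rho_{\rm fc}\mu_i}$ converge to those of $\mathrm{Sine}_1$, when tested against smooth compactly supported functions.

The local counts of $\mathrm{Sine}_1$ have exponential moments, so this implies convergence in distribution.

**Choice of parameters.** Fix a countable family of test functions. It uses all finite lists of points $w_j$ with rational coordinates, and for each list a countable set of functions $F$ that is dense in the supremum norm. Let $T=T_N\to\infty$ so slowly that the following hold.

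1. The conclusion of Proposition 10 holds for each member of the family.
2. With probability $1-o(1)$, we have $|s(w)|\le C$ and $\operatorname{Im}s(w)\ge c$ throughout the box $|\operatorname{Re}w|\le T^5$, $T^{1/3}\le\operatorname{Im}w\le T^6$.
3. We have $s(T\zeta)\to m_*$ in probability, locally uniformly in $\zeta\in\mathbb H$.

To obtain property 2, apply Proposition 2(3) at the $O(T^{11})$ integer points of the box. The total failure probability is $O(T^{11-40/3})+o(1)$. The Schwarz–Pick lemma extends the bounds to the whole box. Property 3 follows from Proposition 2(2) and Vitali's theorem.

We work on the event in property 2. Apply Lemma 11 to $X=X_N$ with $\Lambda=T^5$, and put
$$\widehat X=X_N+\sqrt T\,PWP-TbP.$$
By (5.2), $\|B\|_{\rm HS}^2\le C/\Lambda$. The error in Lemma 11 is therefore $O(T^{-1/2})$. For every test function in the family,
$$\mathbb E\Phi(\widehat X)-\mathbb E\Phi(X_N)\to0.\tag{7.1}$$

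**Regularity of the initial data.** Let $n=\operatorname{rank}P$ and $s_P(w)=\operatorname{Tr}PR(w)$. A term-by-term comparison gives $|b-\operatorname{Re}s(i\Lambda)|\le\operatorname{Im}s(i\Lambda)$, so $|b|\le C$. Moreover,
$$|s(w)-s_P(w)-b|\le2|w|\,\|B\|_{\rm HS}^2\le C|w|/\Lambda\qquad(|w|\le\Lambda/2).\tag{7.2}$$
For a small constant $\theta>0$, it follows that $\operatorname{Im}s_P(w)\ge c$ when $|\operatorname{Re}w|\le\theta\Lambda$ and $T^{1/3}\le\operatorname{Im}w\le\theta\Lambda$. In particular,
$$n\ge\theta\Lambda\operatorname{Im}s_P(i\theta\Lambda)\ge c\Lambda.$$
Together with (5.2), this gives $n\asymp T^5$.

For $|\operatorname{Re}w|\le\theta\Lambda$ and $\theta\Lambda\le\operatorname{Im}w\le10n$, we have
$$\operatorname{Im}s_P(w)\ge\frac{n\operatorname{Im}w}{4\Lambda^2+(\operatorname{Im}w)^2}\ge c.$$
In both ranges, $\operatorname{Im}s_P\le\operatorname{Im}s\le C$.

The matrix $\widehat X$ is block diagonal. Its block on the range of $P'$ has no spectrum in $[-\Lambda,\Lambda]$. In an eigenbasis of $X_N$, its block on the range of $P$ is $n(V+\sqrt{t/n}\,W_n)$. Here $W_n$ is an $n\times n$ GOE matrix, and
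$$V=\frac1n(X_N-Tb)\big|_{\operatorname{Ran}P},\qquad t=\frac Tn\asymp n^{-4/5},\qquad m_V(\zeta)=s_P(n\zeta+Tb).$$
Take $y_*=n^{-9/10}$, $x_*=n^{-1/5}$ and $\delta=1/20$. Then $ny_*\asymp T^{1/2}$, $nx_*+T|b|=O(T^4)$ and $\|V\|\le C$. The preceding bounds therefore verify all hypotheses of the Landon–Sosoe–Yau theorem, with deterministic constants.

**The density.** The number $m_{\rm fc}(iy)$ is the unique fixed point in $\mathbb H$ of
$$\omega\mapsto s_P\big(iny+T(\omega+b)\big).$$
Fix $0<\delta'<\operatorname{Im}m_*/4$. By property 3 and (7.2), with probability $1-o(1)$ this map sends the closed disc $|\omega-(m_*-b)|\le\delta'$ into itself for all sufficiently small $y>0$. By Brouwer's theorem, the fixed point lies in this disc. Since $b$ is real, $\rho_{\rm fc}\to\rho$ in probability.

The Landon–Sosoe–Yau theorem applies, conditionally on $H$, along every sequence of realizations in these good events. Hence the eigenvalue process of $\rho\widehat X$ converges in distribution to $\mathrm{Sine}_1$.

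**Return to the graph.** By Proposition 2(1), $s(i)$ is tight. So $s$ is tight in the space of holomorphic functions $\mathbb H\to\overline{\mathbb H}$, with the topology of locally uniform convergence. Take any subsequence along which $s$ converges in law, and call the limit $s_\infty$.

Put $\widehat s(w)=\operatorname{Tr}(\widehat X-w)^{-1}$. By (7.1), the finite-dimensional laws of $\widehat s$ at rational points converge vaguely to those of $s_\infty$. The limits are probability measures, so the convergence is weak. Thus $\widehat s$ also converges in law to $s_\infty$.

Locally uniform convergence of such functions implies vague convergence of the measures in their Herglotz representations. For $s$ and $\widehat s$, these measures are the eigenvalue counting measures of $X_N$ and $\widehat X$. The two point processes therefore have the same limit in law along the subsequence.

Every subsequence has a further subsequence of this kind. Hence the eigenvalue process of $\rho X_N=N\rho(H-E)$ converges in distribution to $\mathrm{Sine}_1$. ∎
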